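\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\SO}{SO}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Horizontal maps and $3$-plane fields]
      {Horizontal maps and $3$-plane fields\\ on $6$-manifolds}
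\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bryant attached a conformal structure and a Cartan connection to each
nondegenerate $3$-plane field on a $6$-manifold. Both are preserved by
diffeomorphisms that preserve the plane field.

This note treats arbitrary maps that carry integral curves of one such
plane field to integral curves of another, that is, locally Lipschitz
maps for the Carnot--Carath\'eodory distances. I prove that, if the
domain is connected, such a map either has image of measure zero or is
a smooth local equivalence at every point. Neither injectivity nor
nondegeneracy of the differential is assumed, and the plane fields need
not be flat or analytic. The same holds for free $n$-plane fields for
every $n\ge3$. The main step is a unique continuation theorem on the
flat model.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

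\section{Introduction}\label{sec:intro}

In~\cite{Bryant}, Bryant studies smooth $3$-plane fields~$D$ on
$6$-manifolds~$M$ such that $D+[D,D]=TM$. He associates to~$D$ a
conformal structure of split type and an $\mathfrak{so}(4,3)$-valued
Cartan connection, the latter going back to Tanaka~\cite{Tanaka}.
A diffeomorphism that preserves~$D$ preserves both, and hence also the
fundamental curvature tensor~$\cS$, which vanishes exactly when $D$ is
flat. Hammerl and Sagerschnig~\cite{HS} later described these conformal
structures by means of twistor spinors. Doubrov and Slov\'ak~\cite{DS}
studied the analogous geometry of \emph{free $n$-plane fields}, those of
rank~$n$ with $D+[D,D]=TM$ on a manifold of dimension $n(n{+}1)/2$.

In that work the maps are smooth and invertible from the outset.
Since Pansu's paper~\cite{Pansu}, it has been a problem to decide how
much of this kind of rigidity holds for rougher maps. On Carnot groups,
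$1$-quasiconformal maps are smooth~\cite{CC}. On Carnot groups of finite
type, which include the flat models here, a local diffeomorphism
preserving the plane field is smooth if it is~$C^2$~\cite{OW}, or
even~$C^1$~\cite{Austin,Lelmi}. Kleiner, M\"uller and Xie~\cite{KMX}
conjectured the same for quasiconformal homeomorphisms. They also proved
rigidity theorems, on products and on complex Heisenberg groups, for
Sobolev maps whose differential is invertible almost everywhere.

In this note, I drop smoothness and invertibility together.
A \emph{$D$-curve} is an absolutely continuous curve $[0,1]\to M$ that is
tangent to~$D$ almost everywhere. A map $f:(M,D)\to(M',D')$ is
\emph{horizontal} if $f\circ c$ is a $D'$-curve for each $D$-curve~$c$.
By Lemma~\ref{lem:lip}, this means that $f$ is locally Lipschitz for the
Carnot--Carath\'eodory distances. A \emph{local equivalence} is a smooth
local diffeomorphism with $f_*D=D'$.

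\begin{theorem}\label{thm:main}
Let $D$ and $D'$ be smooth free $n$-plane fields on $M$ and~$M'$, where
$n\ge3$ and $M$ is connected. If $f:M\to M'$ is horizontal, then either
$f(M)$ has measure zero or $f$ is a local equivalence on all of~$M$.
\end{theorem}

For $n=3$, it follows that Bryant's conformal structure, connection and
tensor~$\cS$ are preserved by every horizontal map whose image is not
null. The theorem applies in particular to bi-Lipschitz homeomorphisms,
but its main content is global: a horizontal map cannot fold or branch,
and it cannot be nondegenerate in one region and degenerate in another.
For example, a horizontal map of nonzero degree between closed connected
manifolds is a smooth covering.

In~\S\ref{sec:laws}, I derive conservation laws that are cubic in the
first derivatives of a horizontal map. In the flat case they are
instances of the pullback theorem of~\cite{KMX}, and the idea of proving
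them by smoothing is taken from there.

The central argument is in~\S\ref{sec:uc}. It shows that a horizontal map
of the flat model that is the identity on a set of positive measure is
the identity. It is modeled on the Skoda--El~Mir theorem
\cite[Ch.~III]{Demailly}, by which the restriction of a closed positive
current to an analytic subset is again closed. The graph of the map
plays the part of the current, and the diagonal that of the subset.

In~\S\ref{sec:reg}, I prove a local criterion for smoothness by the
classical blow-up method for elliptic systems~\cite{Giaquinta}; for that
method on Carnot groups, see~\cite{CG}. In~\S\ref{sec:proof}, the Cartan
connection is used to show that a horizontal map does not degenerate at
a suitable boundary point of its regular set. The theorem then follows
from the two preceding sections.

\section{The equations of a horizontal map}\label{sec:laws}

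\subsection{Adapted charts}
Near any point of~$M$ there are coordinates
$(x,y)\in\bbR^n\times\Lambda^2\bbR^n$ in which $D$ is spanned by the
vector fields
\[
X_a=a\cdot\partial_x+\bigl(h(x,y)a\bigr)\cdot\partial_y,\qquad a\in\bbR^n,
\]
where $h(x,y):\bbR^n\to\Lambda^2\bbR^n$ is linear. Write $X_i=X_{e_i}$,
$\nabla=(X_1,\dots,X_n)$ and $\dv Z=\sum X_iZ^i$. An $\bbR^n$-valued
function~$Z$ is also regarded as the vector field $\sum Z^iX_i$.
Integrals refer to Lebesgue measure.

The \emph{flat model}~$\bbF_n$ is the case $h(x,y)a=-x\wedge a$. Its
fields~$X_a$ are left-invariant for the group law
$(x,y)(\tilde x,\tilde y)=(x+\tilde x,\,y+\tilde y-x\wedge\tilde x)$.

Given a point~$p$ in a chart, replace $x$ by $\tilde x=x-x_p$ and $y$ by
\[
\tilde y=L_p\bigl(y-y_p-h(p)\tilde x-q_p(\tilde x)\bigr),
\]
with $L_p$ linear and $q_p$ quadratic. One can choose $q_p$ to remove the
symmetric part of the term of~$h$ that is linear in~$\tilde x$. The skew
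part is an automorphism of~$\Lambda^2\bbR^n$, because $D$ is free, and it
can be normalized by~$L_p$. This gives the \emph{standard chart at~$p$},
which depends smoothly on~$p$, has the same fields~$X_a$, and satisfies
\be\label{eq:standard}
h(x,y)a=-x\wedge a+O(|x|^2+|y|).
\ee
Let $Q_r=\{|x|<r,\ |y|<r^2\}$, and let $Q(p,r)$ be this box in the
standard chart at~$p$. Its volume is comparable to~$r^{n^2}$. Set
\[
\|g\|_{p,r}=\Bigl(\avg_{Q(p,r)}|g|^2\Bigr)^{1/2}.
\]
The \emph{$(p,r)$-coordinates} are $(x/r,\,y/r^2)$, where $(x,y)$ is the
standard chart at~$p$. By~\eqref{eq:standard}, in these coordinates the
fields $rX_a$ converge in $C^\infty_{\rm loc}$ to those of~$\bbF_n$ as
$r\to0$, locally uniformly in~$p$.

\subsection{Analytic background}\label{ssec:facts}
Choose a metric on~$D$, and let $d(p,q)$ be the infimum of the lengths of
$D$-curves from $p$ to~$q$. The following standard facts hold locally,
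with uniform constants, for small~$r$.

\smallskip\noindent(A) \emph{Ball-box theorem}~\cite{NSW}.
The distance $d(p,q)$ is comparable to
\be\label{eq:gauge}
|x_q-x_p|+|y_q-y_p-h(p)(x_q-x_p)|^{1/2}.
\ee
Thus the boxes $Q(p,r)$ are comparable to $d$-balls, and the Lebesgue
differentiation theorem holds for them.

\smallskip\noindent(B) \emph{Poincar\'e inequality}~\cite{Jerison}.
There is a $\kappa\in(0,1)$ such that, for $m=1,2$,
\[
\inf_c\avg_{Q(p,\kappa r)}|g-c|^m\le Cr^m\avg_{Q(p,r)}|\nabla g|^m.
\]

\smallskip\noindent(C) \emph{Compactness.} If $r_k\to0$, and $g_k$ and
$r_k\nabla g_k$ are bounded in $L^2(Q_s)$ in the $(p_k,r_k)$-coordinates,
then $(g_k)$ is precompact in $L^2_{\rm loc}(Q_s)$. Indeed, work in these
coordinates and apply (A) and~(B) on a cover of bounded overlap by balls
of radius~$|z|^{1/2}$. This gives
$\|g_k(\cdot+z)-g_k\|_{L^2}\le C|z|^{1/2}$ on compact subsets.

\smallskip\noindent(D) \emph{Maximal estimate}~\cite{RS}. If $U$ is small
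and $U_1\Subset U$, then for each $g\in L^2(U)$ there is a solution of
$\dv\nabla\varphi=g$ with
$\|X_iX_j\varphi\|_{L^2(U_1)}\le C\|g\|_{L^2(U)}$.

\smallskip\noindent(E) \emph{Subellipticity}~\cite{Hormander,RS}. There
is a $\sigma>0$ such that $g,\nabla g\in H^s_{\rm loc}$ implies
$g\in H^{s+\sigma}_{\rm loc}$. Here $H^s$ is the ordinary Sobolev space.
\smallskip

By Friedrichs' lemma, an equation $\dv Z=R$ with $Z,R\in L^2$ can be
tested against any compactly supported $g$ with $g,\nabla g\in L^2$.

\begin{lemma}\label{lem:lip}
A map $f:M\to M'$ is horizontal if and only if it is locally Lipschitz
with respect to $d$ and~$d'$.
\end{lemma}

\begin{proof}
By~(A), the $D$-curves are the curves that are absolutely continuous
for~$d$. Hence locally Lipschitz maps are horizontal. If $f$ is not
Lipschitz near~$p$, choose $p_k\ne q_k$ within $2^{-k}$ of~$p$ with
$d'(f(p_k),f(q_k))\ge2^kd(p_k,q_k)$. For each~$k$ in turn, make
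$\lceil2^{-k}/d(p_k,q_k)\rceil$ round trips from $p_k$ to~$q_k$, and then
go to~$p_{k+1}$, always along nearly shortest $D$-curves. At constant
speed, this is a $D$-curve ending at~$p$. Its image has infinite length,
so $f$ is not horizontal.
\end{proof}

Let $f$ be horizontal, and write $f=(u,v)$ in an adapted chart $(x',y')$
on~$M'$. Since $f$ is Lipschitz along the integral curves of the~$X_i$,
the derivatives $X_if$ are bounded functions that obey the chain rule.
Define the matrix $A=\nabla u$ by $Aa=X_au$. Almost everywhere,
\be\label{eq:contact}
X_av=h'(f)\,Aa.
\ee
Charts will be shrunk without comment. Constants may depend on the
charts and on the Lipschitz constant of~$f$.

\subsection{Smoothing}
A family of functions converges \emph{boundedly} if it is uniformly
bounded and converges almost everywhere.

\begin{lemma}\label{lem:smoothing}
There are smooth maps $f_\ve=(u_\ve,v_\ve)$, converging uniformly to~$f$,
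such that, with $\Theta_i=X_iv_\ve-h'(f_\ve)X_iu_\ve$, the functions
\[
X_if_\ve-X_if,\qquad \ve X_jX_if_\ve,\qquad \ve^{-1}\Theta_i,
\qquad X_j\Theta_i
\]
converge boundedly to zero as $\ve\to0$.
\end{lemma}

\begin{proof}
Fix an even test function~$\rho$ of integral~$1$. For $p=(x,y)$, set
\[
g_\ve(p)=\int g\bigl(x+\ve s,\ y+\ve h(p)s+\ve^2s'\bigr)\,
\rho(s,s')\,\d s\,\d s'.
\]
This operator fixes the affine functions of~$x$. If $g$ is smooth, then
$g_\ve=g+O(\ve^2)$ in~$C^2$. The kernel of the operator is
\[
\ve^{-n^2}\rho\Bigl(\frac{x_q-x}{\ve},\
\frac{y_q-y-h(p)(x_q-x)}{\ve^2}\Bigr).
\]
Applying $X_i$, in the variable~$p$, to the second argument gives
$-\ve^{-2}(X_ih)(x_q-x)$. Hence $m$ horizontal derivatives of the kernel
are $O(\ve^{-n^2-m})$ for $m=1,2$. By~(B),
\be\label{eq:moll}
|X_ig_\ve(p)|+\ve|X_jX_ig_\ve(p)|\le C\avg_{Q(p,C\ve)}|\nabla g|.
\ee

Fix~$p$ and put $W=v-h'(f(p))\,u$. Then
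\be\label{eq:W}
\begin{aligned}
X_iW&=\bigl(h'(f)-h'(f(p))\bigr)X_iu,\\
\Theta_i&=X_iW_\ve-\bigl(h'(f_\ve)-h'(f(p))\bigr)X_iu_\ve.
\end{aligned}
\ee
On $Q(p,C\ve)$, both $f-f(p)$ and $\nabla W$ are $O(\ve)$. The uniform
bounds now follow from \eqref{eq:moll} and~\eqref{eq:W}.

Suppose that $p$ is a Lebesgue point of~$\nabla f$, and let
$\ell=f(p)+\sum(x^j-x^j_p)X_jf(p)$. The function $f-\ell$ is
$d$-Lipschitz and vanishes at~$p$. By~(B), its mean oscillation on
$Q(p,r)$ is~$o(r)$. Therefore
\be\label{eq:diff}
\sup_{Q(p,r)}|f-\ell|=o(r).
\ee
Together with~\eqref{eq:moll} for $f-\ell$, this shows that, at~$p$,
\[
f_\ve=f+o(\ve),\qquad X_if_\ve\to X_if,\qquad \ve X_jX_if_\ve\to0.
\]
Let $c_{ji}=\d h'(X_jf)\,X_iu$, evaluated at~$p$. Since $D$ is free, the
functionals $X_i|_p$ and $X_jX_i|_p$ are linearly independent. So there
is a smooth~$\Pi$ with $X_i\Pi(p)=0$ and $X_jX_i\Pi(p)=c_{ji}$. Both
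$X_iW$ and $X_i\Pi$ differ from $\sum_jc_{ji}(x^j-x^j_p)$ by $o(\ve)$ in
the mean on $Q(p,C\ve)$. By~\eqref{eq:moll} for $W-\Pi$, one has
$X_iW_\ve(p)=o(\ve)$ and $X_jX_iW_\ve(p)\to c_{ji}$. Now \eqref{eq:W}
gives $\Theta_i(p)=o(\ve)$ and $X_j\Theta_i(p)\to0$.
\end{proof}

\subsection{Conservation laws}
For $a,b,\xi,\zeta\in\bbR^n$ and a matrix~$A$, define
\be\label{eq:Z}
J=\la\xi\wedge\zeta,\,Aa\wedge Ab\ra,\qquad
Z=J\,\bigl((\zeta\cdot Ab)\,a-(\zeta\cdot Aa)\,b\bigr).
\ee
Then
\be\label{eq:ZJ}
\xi\cdot AZ=J^2,\qquad \zeta\cdot AZ=0.
\ee
A linear combination of the cubic maps $A\mapsto Z$ will be called
\emph{conserved}.

\begin{proposition}\label{prop:laws}
If $f$ is horizontal and $Z$ is conserved, then
\[
\dv Z(A)=R(p,f,A)
\]
in the sense of distributions, where $R$ is a polynomial in~$A$ with
smooth coefficients. If source and target are the flat model, then $R=0$.
\end{proposition}

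\begin{proof}
Multiply $\d y'-h'\d x'$ by a smooth invertible matrix to obtain a
$\Lambda^2\bbR^n$-valued $1$-form~$\theta$ with
$\d\theta(X'_a,X'_b)=2\,a\wedge b$. In the flat case,
$\theta=\d y'+x'\wedge\d x'$. Put
\[
\omega=\la\xi\wedge\zeta,\theta\ra\wedge\d(\zeta\cdot x').
\]
Modulo~$\theta$, the exterior derivative of the first factor is
$2\,\d(\xi\cdot x')\wedge\d(\zeta\cdot x')$. Hence
$\d\omega\equiv0\bmod\theta$, and $\d\omega=0$ in the flat case.

By Lemma~\ref{lem:smoothing}, $\ve^{-1}\theta(X_if_\ve)$ and
$X_j\bigl(\theta(X_if_\ve)\bigr)$ tend boundedly to zero. The formula
for the exterior derivative of $f_\ve^*\theta$ then shows that
$\theta([X_i,X_j]f_\ve)$ tends boundedly to $-2\,Ae_i\wedge Ae_j$.
For a smooth vector field $V=\sum c^iX_i+\sum_{i<j}c^{ij}[X_i,X_j]$, put
$\bar V=\sum_{i<j}c^{ij}e_i\wedge e_j$. Then, boundedly,
\be\label{eq:limits}
\ve\,Vf_\ve\to0,\qquad\theta(Vf_\ve)\to-2(\Lambda^2A)\bar V.
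\ee
So $s=f_\ve^*\omega$ satisfies
\[
s(X_b,V)\to2\,\la\xi\wedge\zeta,(\Lambda^2A)\bar V\ra\,(\zeta\cdot Ab)
\]
boundedly. Now take $V=[X_a,X_b]$. One has
\begin{multline*}
X_a\,s(X_b,V)-X_b\,s(X_a,V)+V\,s(X_a,X_b)\\
=\d s(X_a,X_b,V)-s([X_a,V],X_b)+s([X_b,V],X_a).
\end{multline*}
The left side tends to $2\dv Z$ as a distribution, with $Z$ as
in~\eqref{eq:Z}. The last two terms converge boundedly to expressions of
the required form. So does $\d s(X_a,X_b,V)$: each term of $\d\omega$
contains a factor~$\theta$, and by~\eqref{eq:limits} only the terms in
which that factor is evaluated on $Vf_\ve$ survive in the limit. In the
flat case the right side is zero.
\end{proof}

If $Z$ is conserved and $S$ is a constant matrix, then $A\mapsto Z(SA)$
is conserved, since this only replaces $\xi,\zeta$ by
${}^tS\xi,{}^tS\zeta$. Consequently,
\be\label{eq:bounded}
|\dv Z(SA)|\le C,\quad\text{uniformly for $S$ in a bounded set.}
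\ee

\subsection{Some linear algebra}
Write
\[
\Lambda^2A=\mu(A)\,I+T(A),\qquad \tr T(A)=0,\qquad
t(A)=\tfrac1n\,\mu(A)\tr A.
\]
Then
\be\label{eq:tlin}
t(I+\Xi)=1+\tfrac3n\tr\Xi+O(|\Xi|^2).
\ee
The next lemma uses $n\ge3$. In it, $A$ ranges over a bounded set.

\begin{lemma}\label{lem:algebra}
\begin{enumerate}
\item The matrix $t(A)A$ differs from a scalar matrix by $O(|T|)$.
\item $|A-I|\le C\bigl(|T|+|t-1|\bigr)$.
\item There are conserved $Z_1,\dots,Z_n$ with $Z_i=t\,e_i+O(|T|)$.
\item There is a matrix $\bZ_0(A)$ with conserved rows such that
$\bZ_0=O(|T|)$ and $\la\bZ_0(A),A-I\ra\ge|T|^2$.
\item There is a matrix $\bZ(A)$ with conserved rows whose derivative
satisfies $\la\bZ'(I)\,\Xi,\Xi\ra\ge c\,|\Xi|^2$ for all~$\Xi$, with $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
From $Aa\wedge(\Lambda^2A)(a\wedge b)=0$ one gets
$\mu\,Aa\wedge a\wedge b=O(|T|)$ for unit vectors $a,b$. As $n\ge3$, only
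scalar matrices $B$ satisfy $Ba\wedge a\wedge b=0$ for all $a,b$. Hence
\be\label{eq:muA}
\mu A=t\,I+O(|T|).
\ee
Multiplication by $\frac1n\tr A$ gives~(1).

Let $\nu=|T|+|t-1|$. Then $\mu A=I+O(\nu)$. Applying $\Lambda^2$ and
taking the trace gives $\mu^3=1+O(\nu)$. So $\mu=1+O(\nu)$, and (2)
follows.

For~(3), take $a=\xi=e_i$ and $b=\zeta=e_j$ with $j\ne i$. Then
$J=\mu+O(|T|)$, and \eqref{eq:muA} applies.

For~(4), consider the quadruples with $\xi\cdot a=\xi\cdot b=0$. For
these, $J=\la\xi\wedge\zeta,T(a\wedge b)\ra$ is linear in~$T$. If all of
these linear forms vanish on an endomorphism of~$\Lambda^2\bbR^n$, then
every decomposable bivector is an eigenvector, so the endomorphism is
scalar. Thus finitely many of them satisfy $\sum J^2\ge|T|^2$. Put
$\bZ_0=\sum\xi\,{}^tZ$. Since $\xi\cdot Z=0$, equation~\eqref{eq:ZJ} gives
$\la\bZ_0,A-I\ra=\sum J^2$.

For~(5), let $\bZ_1$ have rows $Z_1,\dots,Z_n$, and put
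$\bZ=K\bZ_0+\bZ_1$. If $A=I+\Xi$, then
\[
\la\bZ(A)-\bZ(I),\Xi\ra\ge K|T|^2+(t-1)\tr\Xi-C|T|\,|\Xi|.
\]
By \eqref{eq:tlin} and~(2), the right side is at least
$c|\Xi|^2-C|\Xi|^3$ when $K$ is large.
\end{proof}

\section{Unique continuation on the flat model}\label{sec:uc}

\begin{proposition}\label{prop:uc}
Let $U\subset\bbF_3$ be open and connected, and let $f:U\to\bbF_3$ be
horizontal. If $f$ is the identity on a set of positive measure, then
$f$ is the identity on~$U$.
\end{proposition}

\begin{proof}
Identify $\wedge$ with the cross product on~$\bbR^3$. The displacement
$p^{-1}f(p)$ has components $\delta=u-x$ and $w=v-y+x\times u$.
By~\eqref{eq:contact},
\be\label{eq:disp}
X_a\delta=(A-I)a,\qquad X_aw=-\delta\times(A+I)a.
\ee
For $\ve\ge0$, let $K_\ve=\{|\delta|\le\ve,\ |w|\le\ve^2\}$. Thus $K_0$
is the fixed set of~$f$, and $A=I$ almost everywhere on~$K_0$. Fix
$\eta\in C^\infty_c(U)$.

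\smallskip\emph{Step 1.} I claim that
\be\label{eq:tube}
\int_{K_\ve}\eta^2\,|T(A)|^2\le C\ve^2.
\ee
Let $\xi,\zeta,m=\xi\times\zeta$ be an orthonormal basis. Let $J$ and $Z$
be given by~\eqref{eq:Z} with $(a,b)=(\zeta,m)$, so that $J=m\cdot T\xi$.
Finitely many such bases satisfy $|T|^2\le C\sum J^2$, so it suffices to
prove~\eqref{eq:tube} with $J^2$ in place of~$|T|^2$.

Let $\tilde Z$ be obtained from~$Z$ by exchanging $\xi$ and~$\zeta$
in~\eqref{eq:Z}, keeping $a$ and~$b$ fixed. Both $Z$ and $\tilde Z$ are
divergence-free and orthogonal to~$\xi$. Set
\[
\alpha=\xi\cdot\delta,\qquad\beta=\alpha\,(\zeta\cdot\delta)-m\cdot w.
\]
For $c\perp\xi$, equation~\eqref{eq:disp} gives $X_c\alpha=\xi\cdot Ac$
and $X_c\beta=2\alpha\,\zeta\cdot Ac$. By~\eqref{eq:ZJ}, any smooth
functions $F$ and $G$ of $(\alpha,\beta)$ therefore satisfy
\be\label{eq:FG}
Z(F)+\tilde Z(G)=J^2\,(F_\alpha+2\alpha\,G_\beta).
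\ee
Put $\lambda^2=\alpha^2+\ve^2$ and $N^4=\lambda^4+\beta^2$, with
$\lambda,N>0$, and choose
\[
F=\frac{\alpha}{N^2},\qquad G=\frac{2\alpha\beta}{3\lambda^4+\beta^2}.
\]
Then $|F|+|G|\le3/N$. In terms of $s=\beta^2/\lambda^4$ and
$\tau=\alpha^2/\lambda^2\in[0,1]$,
\[
\lambda^2(F_\alpha+2\alpha\,G_\beta)=\frac{1-\tau}{(1+s)^{1/2}}+\tau\,k(s),
\qquad k(s)=\frac{s-1}{(1+s)^{3/2}}+\frac{4(3-s)}{(3+s)^2}.
\]
The function $k$ is positive on $[0,\infty)$. For $s\le1$, this follows
from
\[
4(3-s)-(1-s)(3+s)^2=3-s+5s^2+s^3>0.
\]
For $1\le s\le3$, it is clear. For $s\ge3$, it follows from
$4(1+s)^{3/2}\le(s+5)(s+1)\le(s+3)^2$. Since also $s^{1/2}k(s)\to1$ as
$s\to\infty$, there is a $c>0$, independent of~$\ve$, with
\[
F_\alpha+2\alpha\,G_\beta\ge c\,N^{-2}.
\]
Test $\dv Z=0$ against $\eta^2F$ and $\dv\tilde Z=0$ against~$\eta^2G$,
and add. As $|Z|+|\tilde Z|\le C|J|$, equation~\eqref{eq:FG} yields
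\[
c\int\eta^2\,\frac{J^2}{N^2}\le C\int|\eta|\,|\nabla\eta|\,\frac{|J|}{N}.
\]
Hence $\int\eta^2J^2N^{-2}\le C$. Since $N\le C\ve$ on~$K_\ve$, this
proves~\eqref{eq:tube}.

Now $T(A)=0$ almost everywhere on~$K_0$, and the sets
$K_\ve\setminus K_0$ decrease to the empty set. So \eqref{eq:tube} and
the Cauchy--Schwarz inequality give
\be\label{eq:small}
\lim_{\ve\to0}\ \frac1\ve\int_{K_\ve\cap U_1}|T(A)|=0
\qquad\text{for each }U_1\Subset U.
\ee

\smallskip\emph{Step 2.} For the moment, regard $(\delta,w)$ as
coordinates on~$\bbR^6$. Let $\psi$ be a test function supported in
$\{|\delta|<1,\ |w|<1\}$, let $V=\partial_w\psi$, and define
\[
\Phi=\curl_\delta(\delta\times V)
=(\partial_\delta\cdot V)\,\delta-2V-(\delta\cdot\partial_\delta)V.
\]
The last two terms are gradients in~$w$, and the first is a multiple
of~$\delta$. Hence
\be\label{eq:Phi}
\partial_\delta\cdot\Phi=0,\qquad
\sum_i(\delta\times e_i)\cdot\partial_w\Phi_i=-\delta\cdot\curl_w\Phi=0.
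\ee
The value $\Phi(0)=-2\,\partial_w\psi(0)$ can be any vector.

Let $\Phi^\ve=\Phi(\delta/\ve,\,w/\ve^2)$, a function on~$U$ that vanishes
outside~$K_\ve$. By~\eqref{eq:disp}, one has $|\nabla\Phi^\ve|\le C/\ve$
on the support of~$\eta$, and
\[
\dv\Phi^\ve=\frac1\ve\sum_i\Bigl((A-I)e_i\cdot\partial_\delta\Phi_i
-\bigl(\tfrac\delta\ve\times(A+I)e_i\bigr)\cdot\partial_w\Phi_i\Bigr),
\]
where the derivatives of~$\Phi$ are evaluated at $(\delta/\ve,w/\ve^2)$.
By~\eqref{eq:Phi}, this expression vanishes when $A$ is \emph{any} scalar
matrix. So Lemma~\ref{lem:algebra}(1) gives
$|t\,\dv\Phi^\ve|\le C|T|/\ve$.

Take the fields $Z_i=te_i+O(|T|)$ of Lemma~\ref{lem:algebra}(3), test
$\dv Z_i=0$ against $\eta\,\Phi_i^\ve$, and sum over~$i$. For $\ve\le1$,
the result is
\[
\Bigl|\int t(A)\,\Phi^\ve\cdot\nabla\eta\Bigr|
\le\frac C\ve\int_{K_\ve\cap\,\mathrm{supp}\,\eta}|T(A)|.
\]
By \eqref{eq:small} and dominated convergence,
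$\int_{K_0}\Phi(0)\cdot\nabla\eta=0$. Thus the characteristic function
of~$K_0$ is annihilated by each~$X_a$, and so by their brackets. It is
therefore constant almost everywhere. Since $K_0$ is closed in~$U$ and
has positive measure, $K_0=U$.
\end{proof}

\begin{corollary}[Half-spaces]\label{cor:half}
Let $n\ge3$ and $0\ne\nu\in\bbR^n$. A horizontal map $f:\bbF_n\to\bbF_n$
that is the identity on $\{\nu\cdot x<0\}$ is the identity.
\end{corollary}

\begin{proof}
Each linear map $\bbR^k\to\bbR^l$ induces a horizontal homomorphism
$\bbF_k\to\bbF_l$, which will be denoted by the same letter. If
$f(p)\ne p$, choose a surjection $\pi:\bbR^n\to\bbR^3$ with
$\pi(p^{-1}f(p))\ne0$. The images of the right inverses of~$\pi$
span~$\bbR^n$, so some right inverse~$\iota$ has image not contained
in~$\nu^\perp$. The horizontal map
$q\mapsto\pi\bigl(p^{-1}f(p\,\iota(q))\bigr)$ of~$\bbF_3$ is then the
identity on a nonempty open set, but it moves the origin. This
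contradicts Proposition~\ref{prop:uc}.
\end{proof}

\section{A criterion for smoothness}\label{sec:reg}

In this section, $f$ is a horizontal map between arbitrary free
$n$-plane fields, $n\ge3$, written in adapted charts.

\begin{proposition}\label{prop:reg}
If $\liminf_{r\to0}\|A-I\|_{p_0,r}=0$, then $f$ is a local equivalence
near~$p_0$.
\end{proposition}

The proof follows four lemmas.

\subsection{Estimates for $T$ and $t$}

\begin{lemma}\label{lem:cacc}
For $S$ in a bounded set of matrices and any $b\in\bbR^n$,
\[
\|T(SA)\|_{p,r}\le C\bigl(r^{-1}\|Su-x-b\|_{p,2r}+r\bigr).
\]
\end{lemma}

\begin{proof}
Let $\delta=Su-x-b$. Let $\eta$ be a cutoff supported in $Q(p,2r)$, equal
to~$1$ on $Q(p,r)$, with $|\nabla\eta|\le C/r$. Test $\dv\bZ_0(SA)$
against $\eta^2\delta$. By \eqref{eq:bounded} and
Lemma~\ref{lem:algebra}(4),
\[
\int\eta^2|T(SA)|^2\le
C\int\bigl(\eta\,|\nabla\eta|\,|T(SA)|\,|\delta|+\eta^2|\delta|\bigr).
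\]
Now use Young's inequality and $|\delta|\le r^{-2}|\delta|^2+r^2$.
\end{proof}

Since $T$ vanishes on matrices of rank one, this estimate alone does not
control~$A$. The function $t$ is controlled by the following version of
Ne\v cas' inequality.

\begin{lemma}\label{lem:necas}
Let $r_k\to0$ and $r_k/\ve_k\to0$, where $\ve_k>0$. Let $A_k=S_kA$, with
$S_k$ bounded. Suppose that $g_k=(t(A_k)-1)/\ve_k$ converges weakly
to~$g$ in $L^2(Q_2)$ in the $(p_k,r_k)$-coordinates. Then
\[
\limsup\|g_k\|_{p_k,r_k}\le
C\Bigl(\|g\|_{L^\infty(Q_2)}
+\limsup\ve_k^{-1}\|T(A_k)\|_{p_k,2r_k}\Bigr).
\]
\end{lemma}

\begin{proof}
All norms and averages in this proof are over $Q(p_k,2r_k)$. By
Lemma~\ref{lem:algebra}(3) and~\eqref{eq:bounded},
\be\label{eq:gradt}
\dv(g_ke_i+F_{k,i})=O(1/\ve_k),\qquad |F_{k,i}|\le C|T(A_k)|/\ve_k.
\ee
Fix $\eta\in C_c^\infty(Q_2)$ with $\eta=1$ on~$Q_1$, and transfer it
to~$M$ by the $(p_k,r_k)$-coordinates. Use~(D) to solve
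$\dv\nabla\varphi_k=\eta g_k$. By (B) and~(D), a suitable constant can be
subtracted from $\nabla\varphi_k$ to give a field~$\Psi_k$ with
\[
\dv\Psi_k=\eta g_k,\qquad
r_k^{-1}\|\Psi_k\|+\|\nabla\Psi_k\|\le C\|\eta g_k\|.
\]
Then
\[
\|\eta g_k\|^2=\avg\bigl(g_k\dv(\eta\Psi_k)\bigr)
-\avg\bigl(g_k\,\nabla\eta\cdot\Psi_k\bigr).
\]
Testing~\eqref{eq:gradt} against the components of $\eta\Psi_k$ bounds
the first term by
\[
C\bigl(\ve_k^{-1}\|T(A_k)\|+r_k/\ve_k+r_k\|g_k\|\bigr)\,\|\eta g_k\|.
\]
By~(C), the functions $\nabla\eta\cdot\Psi_k$ are precompact in
$L^2(Q_2)$. So, in the second term, $g_k$ can be replaced by~$g$ with an
error~$o(1)$. That term is therefore at most
$C\|g\|_{L^\infty}\|\eta g_k\|+o(1)$. Since $\|g_k\|$ is bounded, the
lemma follows.
\end{proof}

\subsection{Higher derivatives}

\begin{lemma}\label{lem:boot}
\begin{enumerate}
\item If $A$ is H\"older continuous near~$p_0$ and $A(p_0)=I$, then $f$
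is smooth near~$p_0$.
\item On the flat model, suppose that $z,\nabla z\in L^2(Q_\kappa)$ and
$\dv(\bZ'(I)\nabla z)=0$. Then $z$ is smooth, and
$\|z\|_{C^2(Q_{\kappa/2})}\le C(\|z\|_{L^2}+\|\nabla z\|_{L^2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(1), work on a neighborhood on which $\bZ'(A)$ is uniformly positive.
By~(A), both $f$ and $A$ are of class~$C^\gamma$ in the Euclidean sense
for some $0<\gamma<\min(\sigma,1)$. So they lie in $H^s_{\rm loc}$ for
small $s>0$. It suffices to show that, whenever they lie in
$H^s_{\rm loc}$ with $s>0$, they lie in $H^{s+\gamma/3}_{\rm loc}$.

Smooth functions of bounded $H^s_{\rm loc}$ functions are in
$H^s_{\rm loc}$. This applies to $\bZ(A)$, to $R=\dv\bZ(A)$ by
Proposition~\ref{prop:laws}, and to $\nabla f$ by~\eqref{eq:contact}.
By~(E), $f\in H^{s+\gamma}_{\rm loc}$.

Fix a cutoff~$\chi$, and multiply $u$, $A$, $R$ and~$h$ by a second cutoff
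that equals~$1$ near the support of~$\chi$. Let $\Delta_j$ be the
Euclidean Littlewood--Paley projections. The following hold in $L^2$ near
the support of~$\chi$:
\begin{align*}
\Delta_jA,\quad\Delta_j\bZ(A),\quad\dv\Delta_j\bZ(A)&=O(2^{-js}),\\
\Delta_ju,\quad\nabla\Delta_ju-\Delta_jA&=O(2^{-j(s+\gamma)}),\\
\Delta_j\bZ(A)-\bZ'(A)\,\Delta_jA&=O(2^{-j(s+\gamma)}).
\end{align*}
The first two lines use the commutator estimate
$\|[X_i,\Delta_j]g\|_{L^2}\le C2^{-js}\|g\|_{H^s}$. The third holds because
$\bZ$ is a polynomial and, by Bony's paraproduct
decomposition~\cite{Bony81},
\[
\Delta_j(g_1g_2)=g_1\Delta_jg_2+g_2\Delta_jg_1+O(2^{-j(s+\gamma)})
\qquad\text{for }g_1,g_2\in H^s\cap C^\gamma.
\]
Pair $\dv\Delta_j\bZ(A)$ with $\chi^2\Delta_ju$ and integrate by parts.
This gives
\[
c\int\chi^2|\Delta_jA|^2\le\int\chi^2\la\bZ'(A)\Delta_jA,\Delta_jA\ra
=O(2^{-j(2s+\gamma)}).
\]
Hence $A\in H^{s+\gamma/3}_{\rm loc}$, as required.

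For~(2), apply the same argument to $z$, $\nabla z$ and the linear
map~$\bZ'(I)$. No estimates for products or compositions are needed, so
the induction can start at $s=0$. The bound follows from the closed graph
theorem.
\end{proof}

\subsection{Decay of the oscillation}
Let $\bar A_{p,r}$ be the mean of~$A$ on $Q(p,r)$, and put
\[
\cE(p,r)=\|A-\bar A_{p,r}\|_{p,r}+r^{1/2}.
\]

\begin{lemma}\label{lem:decay}
There are $\vartheta,\ve_0\in(0,1)$ such that, for $p$ near~$p_0$, the
inequalities $|\bar A_{p,r}-I|\le\frac12$ and $\cE(p,r)\le\ve_0$ imply
$\cE(p,\vartheta r)\le\frac12\,\cE(p,r)$.
\end{lemma}

\begin{proof}
Fix $\vartheta<\kappa/8$. The constants~$C$ below do not depend
on~$\vartheta$. Suppose that the implication fails along a sequence
$(p_k,r_k)$ with $\ve_k=\cE(p_k,r_k)\to0$. Note that $r_k\le\ve_k^2$.

Let $\bar A_k=\bar A_{p_k,r_k}$ and $\Xi_k=\bar A_k^{-1}A-I$, so that
$\|\Xi_k\|_{p_k,r_k}\le2\ve_k$. Consider
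\[
z_k=\frac{\bar A_k^{-1}u-x-b_k}{\ve_kr_k},\qquad
r_k\nabla z_k=\frac{\Xi_k}{\ve_k},
\]
in the $(p_k,r_k)$-coordinates. By (B) and~(C), for suitable
constants~$b_k$, a subsequence converges in $L^2_{\rm loc}(Q_\kappa)$ to a
function~$z$, and $\Xi_k/\ve_k$ converges weakly to its flat
gradient~$\nabla z$. Moreover, $\|z\|_{L^2}+\|\nabla z\|_{L^2}\le C$.
By~\eqref{eq:bounded},
\[
r_k\dv\bigl(\bZ'(I)\,\Xi_k/\ve_k+O(|\Xi_k|^2/\ve_k)\bigr)=O(r_k/\ve_k).
\]
Both error terms tend to zero in~$L^1$, so $z$ satisfies the system in
Lemma~\ref{lem:boot}(2). With $B=\nabla z(0)$, it follows that $|B|\le C$
and
\[
|z-z(0)-Bx|\le C\vartheta^2,\qquad|\nabla z-B|\le C\vartheta
\qquad\text{on }Q_{4\vartheta}.
\]

Put $S_k=(I+\ve_kB)^{-1}\bar A_k^{-1}$ and $A_k=S_kA$. The first of these
bounds and Lemma~\ref{lem:cacc} give
\[
\limsup\ve_k^{-1}\|T(A_k)\|_{p_k,2\vartheta r_k}\le C\vartheta.
\]
The functions $(t(A_k)-1)/\ve_k$ are bounded in $L^2(Q_\kappa)$.
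By~\eqref{eq:tlin}, they converge weakly to $\frac3n\tr(\nabla z-B)$. So
Lemma~\ref{lem:necas}, applied at the radii~$\vartheta r_k$, gives
\[
\limsup\ve_k^{-1}\|t(A_k)-1\|_{p_k,\vartheta r_k}\le C\vartheta.
\]
By Lemma~\ref{lem:algebra}(2),
$\|A-S_k^{-1}\|_{p_k,\vartheta r_k}\le C\vartheta\ve_k$ for large~$k$.
Hence $\cE(p_k,\vartheta r_k)\le(C\vartheta+\vartheta^{1/2})\,\ve_k$. This
is a contradiction if $\vartheta$ is small enough.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
By hypothesis and~(A), there is a radius~$r$ for which
$\|A-I\|_{p,r}+r^{1/2}$ is as small as desired for all $p$ near~$p_0$.
Since $|\bar A_{p,\vartheta s}-\bar A_{p,s}|\le C_\vartheta\,\cE(p,s)$,
Lemma~\ref{lem:decay} can be applied inductively, with the means staying
within $\frac12$ of~$I$. Thus $\cE(p,\vartheta^jr)\le2^{-j}\ve_0$ for all~$j$
and all $p$ near~$p_0$. The means therefore converge geometrically, and
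comparing them on nested boxes about nearby points shows that $A$ is
H\"older continuous near~$p_0$ (Campanato's criterion).

The hypothesis now gives $A(p_0)=I$, so $f$ is smooth near~$p_0$ by
Lemma~\ref{lem:boot}(1). Its differential at~$p_0$ is invertible on~$D$,
and hence on $TM/D\simeq\Lambda^2D$. So $f$ is a local equivalence
near~$p_0$.
\end{proof}

\section{The Cartan connection and the dichotomy}\label{sec:proof}

Let $H\subset\SO(n{+}1,n)$ be the stabilizer of a null $n$-plane. I use the
solution of the smooth equivalence problem in the following form.
A free $n$-plane field on~$M$, $n\ge3$, determines a principal $H$-bundle
over~$M$ with an $\mathfrak{so}(n{+}1,n)$-valued Cartan
connection~$\gamma$. Every local equivalence~$f$ lifts to a bundle
map~$\hat f$ with $\hat f^*\gamma'=\gamma$, and the lift over a point
depends only on a finite jet of~$f$ there. See \cite{Bryant} for $n=3$,
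and \cite{Tanaka,CS,DS} in general.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Omega\subset M$ be the open set on which $f$ is a local
equivalence. If $p$ is a Lebesgue point of~$A$ with $\det A(p)\ne0$, then
a linear change of~$x'$ makes $A(p)=I$. So $p\in\Omega$ by
Proposition~\ref{prop:reg}.

Suppose that $\Omega$ is empty. Then, at almost every~$p$, one has both
$\det A(p)=0$ and~\eqref{eq:diff}. For such~$p$, the set $f(Q(p,r))$ lies in
a box of radius~$Cr$, and its $x'$-coordinates lie within $o(r)$ of a
hyperplane. So it has measure $o(r^{n^2})$. By the Vitali covering lemma,
the image of the set of these points is null. By~(A), a Lipschitz map
takes null sets to null sets. Thus $f(M)$ is null.

It remains to exclude the case $\emptyset\ne\Omega\ne M$.

\smallskip\emph{A boundary point.} Take a connected chart that meets both
$\Omega$ and its complement. Bony's theorem~\cite{Bony69} says that a
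closed set is invariant under the flow of a smooth vector field if the
field is tangent, at the point of contact, to each Euclidean ball that
touches the set from outside. By Chow's theorem, the complement
of~$\Omega$ is not invariant under all of the~$X_i$. Hence there are a
Euclidean ball $B\subset\Omega$, a point
$p_0\in\partial B\setminus\Omega$, and a field $X=X_i$ that is transverse
to $\partial B$ at~$p_0$.

\smallskip\emph{The differential does not degenerate.} Choose local
sections of the two $H$-bundles near $p_0$ and~$f(p_0)$, and let
$\bar\gamma$ and $\bar\gamma'$ be the pullbacks of the connections.
In these trivializations, $\hat f$ is given on~$\Omega$ by a smooth
$H$-valued function~$g$, and
\be\label{eq:ode}
\d g=g\,\bar\gamma-(f^*\bar\gamma')\,g.
\ee
Since $Xf$ is bounded, this is a linear differential equation with
bounded coefficients along the integral curves of~$X$.

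Near~$p_0$, take coordinates $(s,z)$ with $X=\pm\partial_s$ and
$B=\{s<0\}$. Apply Gronwall's inequality, starting from a compact piece of
a slice $s=-s_0$. It shows that $g$, $g^{-1}$ and $\partial_sg$ are bounded
on~$B$ near~$p_0$. So $g(s,\cdot)$ converges uniformly as $s\to0^-$, and
$g$ has a limit in~$H$ as $p\to p_0$ in~$B$. By~\eqref{eq:ode},
$f^*\bar\gamma'\equiv\mathrm{Ad}(g)\,\bar\gamma$ modulo the Lie algebra
of~$H$. Modulo that algebra, $\bar\gamma$ and $\bar\gamma'$ are coframings.
Therefore $\d f$, and with it~$A$, has an invertible limit as $p\to p_0$
in~$B$. After a linear change of~$x'$, this limit of~$A$ is~$I$.

\smallskip\emph{Blowing up.} Write $f$ in the $(p_0,r)$-coordinates on~$M$
and the $(f(p_0),r)$-coordinates on~$M'$. These maps fix the origin and
are uniformly Lipschitz for the rescaled gauges~\eqref{eq:gauge}, which
converge to the flat gauge. So, along a sequence $r_k\to0$, they converge
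locally uniformly to a Lipschitz map $f_\infty:\bbF_n\to\bbF_n$ that fixes
the origin.

Since $D$ is transverse to $\partial B$ at~$p_0$, the rescaled copies
of~$B$ converge to a half-space $\{\nu\cdot x<0\}$. On it,
$\nabla u_\infty=I$. Together with $f_\infty(0)=0$ and~\eqref{eq:contact},
this gives first $u_\infty=x$ and then $v_\infty=y$ on the half-space.
By Corollary~\ref{cor:half}, $f_\infty$ is the identity on all of~$\bbF_n$.

Lemma~\ref{lem:cacc} now gives $\|T(A)\|_{p_0,2r_k}\to0$. Pass to a
subsequence along which the rescalings of $t(A)-1$ converge weakly in
$L^2(Q_2)$. By~\eqref{eq:gradt} with $\ve_k=1$, the limit has zero
horizontal gradient, so it is constant. It vanishes on the half-space, so
it is zero. By Lemma~\ref{lem:necas}, $\|t(A)-1\|_{p_0,r_k}\to0$. By
Lemma~\ref{lem:algebra}(2), $\|A-I\|_{p_0,r_k}\to0$.
Proposition~\ref{prop:reg} then gives $p_0\in\Omega$, a contradiction.
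\end{proof}

In the following corollaries, the hypotheses on $(M,D)$ and $(M',D')$ are
those of Theorem~\ref{thm:main}. The first is immediate from the theorem
and the naturality of Bryant's constructions.

\begin{corollary}[Conformal invariance]
Let $n=3$. A horizontal map $f:M\to M'$ whose image is not null is a
smooth conformal map for Bryant's conformal structures, and
$f^*\cS'=\cS$ on all of~$M$. In particular, if $\cS$ is nonzero at one
point and $D'$ is flat, then every horizontal map $M\to M'$ has null
image.\qed
\end{corollary}

\begin{corollary}[Coverings]
If $M$ is compact and $M'$ is connected, then every horizontal map
$M\to M'$ either is a smooth covering or has null image.
\end{corollary}

\begin{proof}
A local diffeomorphism from a compact manifold to a connected one is a
covering.
\end{proof}

\begin{corollary}[An identity principle]
If a horizontal map $f:M\to M'$ agrees with a local equivalence
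$f_0:M\to M'$ on a set of positive measure, then $f=f_0$. In particular,
there is no horizontal retraction of~$M$ onto a proper subset of positive
measure.
\end{corollary}

\begin{proof}
The image of~$f$ is not null, so $f$ is a local equivalence. The set on
which $f$ and $f_0$ agree to infinite order is closed, and it contains the
density points of $\{f=f_0\}$. Over a point of this set the lifts $\hat f$
and~$\hat f_0$ agree. Both pull back the coframing $\gamma'$ to~$\gamma$,
so they agree nearby. The set is therefore open, and equals~$M$.
\end{proof}

\begin{remark}[The hypotheses]
The theorem fails for $n=2$: the map
\[
(x^1,x^2,y)\mapsto(x^1,\,x^2+|x^1|,\,y)
\]
is a horizontal homeomorphism of~$\bbF_2$ that is not smooth. Horizontal
maps with null image need not be smooth, as one sees by composing a
Lipschitz function with a Lipschitz $D'$-curve. It is also essential that
the domain be open. Le~Donne and Young~\cite{LY} show that some subset
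of~$\bbF_n$ of positive measure embeds in~$M'$ by a bi-Lipschitz map,
whatever the curvature of~$D'$ may be.
\end{remark}

\begin{remark}[Sobolev maps]
The Lipschitz bound is used in~\S\ref{sec:reg}, in~\eqref{eq:ode}, and in
blowing up at the particular point~$p_0$. I do not know whether
Theorem~\ref{thm:main} extends to all continuous solutions
of~\eqref{eq:contact} with $A\in L^q_{\rm loc}$ for some finite~$q$.
\end{remark}

\end{document}
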